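\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bD}{\overline{\Delta}}
\newcommand{\bN}{\overline{\mathcal{N}}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Fil}{\mathrm{Fil}}
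\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Bst}{\widehat{\mathbb{B}}_{\mathrm{st}}^{+}}

\begin{document}

\title{The $p$-adic monodromy theorem in the non-discrete valuation case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $p$-adic monodromy theorem for every defectless complete non-archimedean field of mixed characteristic, with arbitrary value group and residue field. For discretely valued fields this is the theorem of Shun Ohkubo. The new cases include all spherically complete fields and the completed residue fields of Abhyankar points over $\mathbb{C}_p$. The main step is an $H^1_g=H^1_{\st}$-type theorem, which we obtain by descending cocycles along the prismatic Frobenius.

We deduce that the $p$-adic cohomology of a proper smooth rigid space over such a field is potentially semi-stable. We also show that the hypothesis cannot be omitted: a perfectoid field satisfies the monodromy theorem if and only if it is defectless.
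\end{abstract}

\tableofcontents

\section*{Introduction}
The $p$-adic monodromy theorem says that a de Rham representation of the Galois group of a complete discretely valued field becomes semi-stable over a finite extension. For a perfect residue field it is due to Laurent Berger \cite{Ber}, and Pierre Colmez \cite{Col} gave a second proof. Kazuma Morita \cite{Mor} treated residue fields with a finite $p$-basis, and Shun Ohkubo \cite{Ohk} treated all residue fields.

Later work has concentrated on de Rham local systems on smooth rigid spaces. Local potential semi-stability was proved by Koji Shimizu \cite{Shi} near classical points, by Hansheng Diao, Yong Suk Moon and Zijian Yao \cite{DMY} on curves, and by Heng Du \cite{Du2} in all dimensions. Non-discretely valued fields occur there as residue fields of points; at points of type~III, \cite{DMY} uses Kiran Kedlaya's theorem on fake annuli \cite{Ked}. However, the base field in these works is discretely valued, and the representation is given on a neighbourhood of the point. They do not apply, for example, to a representation of the Galois group of the Gauss point over $\mathbb{C}_p$, where there is no cyclotomic tower from which to build a differential equation.

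Here we return to the Galois group of a field and remove the discreteness of the valuation. What remains is the assumption that $K$ is \emph{defectless}: $[L:K]=e_{L/K}f_{L/K}$ for every finite extension $L/K$. This holds for discretely valued fields, for spherically complete fields, and for the completed residue field of any Abhyankar point of an analytic space over a defectless field (\cite[\S~3.6]{BGR}, \cite[\S~6.3]{Tem}).

\subsection*{Statement of Main Theorem}
Let $K$ be a field of characteristic $0$, complete for a real valuation $v$ with $v(p)=1$. Let $C$ be its completed algebraic closure and $I_K\subset G_K$ the inertia group. We use Fontaine's rings $\A_{\inf}$, $\A_{\cris}$, $\B_{\dr}^+$ attached to $C$, and $\B^+:=\bigcap_n\varphi^n(\A_{\cris}[1/p])$. These are the horizontal rings of \cite{Ohk}.

A \emph{de Rham representation} of $G_K$ is a $p$-adic representation $V$ with a $G_K$-stable $\B_{\dr}^+$-lattice $\Xi\subset\B_{\dr}\otimes V$ such that $\Xi/t\Xi$ has a $G_K$-invariant $C$-basis. The lattice has to be part of the data, since $t\Xi$ is another such lattice when $\mu_{p^\infty}\subset K$. Following Colmez, put
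\[
M(V):=\{e\in\B^+[1/t]\otimes V\mid \varphi^n(e)\in\Xi\text{ for all }n\in\Z\},\qquad
D(V):=W(k_C)[1/p]\otimes_{\B^+}M(V).
\]

Our semi-stable period ring is that of Kazuya Kato and Christophe Breuil (\cite{Kat}, \cite{Bre}), with a variable for every element of the field in place of one for a uniformizer. For $a\in (K^{\ur})^\times$, choose a system $a^\flat\in C^\flat$ of $p$-power roots of $a$. Put
\[
\Bst:=\A_{\cris}\langle w_a\mid a\in (K^{\ur})^\times\rangle[1/p],\qquad
g(1+w_a):=[g(a^\flat)/a^\flat](1+w_a)\quad(g\in I_K).
\]
We call $V$ \emph{semi-stable} if $\Bst\otimes_{\B^+}M(V)$ has an $I_K$-invariant basis.

\begin{mthm}
Assume that $K$ is defectless. Every de Rham representation $V$ of $G_K$ becomes semi-stable over a finite extension of $K$. More precisely, $I_K$ acts on $D(V)$ through a finite quotient, and for $L/K$ finite, $V|_L$ is semi-stable if and only if $I_L$ acts trivially on $D(V)$.
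\end{mthm}

For discretely valued $K$ our semi-stability is the usual one, so Main Theorem contains that of \cite{Ohk} (Proposition~\ref{prop:dvr}). For arbitrary $K$ the first assertion is false, and among perfectoid fields our hypothesis is necessary (Proposition~\ref{prop:defect}). We do not determine all the fields with defect for which the conclusion holds.

\subsection*{Strategy of proof}
We keep the division into two steps used by Colmez and Ohkubo. In a Dieudonn\'e-Manin basis of $M(V)$, inertia acts by a block triangular cocycle $X$. The diagonal blocks give the action on $D(V)$, whose role in the classical case is explained in \cite{Du1}.

The first step is to show that the diagonal blocks have finite image. They are $C$-admissible, so this is a version of Shankar Sen's theorem \cite{Sen}. As Sen does, we work in large abelian subquotients. In place of ramification groups we use traces and an inequality that Osamu Hyodo \cite{Hyo} proved for discrete valuations. Sen theory for general valuation rings has been studied by Tongmu He \cite{He}.

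The second step is to trivialize $X$ over $\Bst$ when it is unipotent. Ohkubo restricts to a perfection of $K$ and applies a theorem of Colmez there, which is not available to us. Instead, we choose a perfectoid Kummer tower $K_\infty/K$ and consider the prismatic cohomology $\Delta^\bullet$ of an integral model of its \v{C}ech nerve. Over annuli close to the locus $p=0$, the cocycle $X$ lifts uniquely to $\Delta^\bullet$. We enlarge the annulus by taking successive Frobenius antecedents. Each antecedent is obstructed at a single point, and the de Rham condition removes the obstruction. The resulting cocycle has logarithmic growth, so a maximum principle makes it cristalline. The Poincar\'e lemma then trivializes it. Our estimates for Frobenius are modelled on those of Bhargav Bhatt and Akhil Mathew for $F$-smooth rings \cite{BM}; compare also \cite[\S~3.6]{BL}.

\subsection*{Structure of paper}
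\S~\ref{sec:pre} collects facts on defectless fields and on $M(V)$, and \S~\ref{sec:Sen} carries out the first step. The rings needed for the second step are constructed in \S~\ref{sec:const}, and their cohomology is studied in \S~\ref{sec:prop}. Main Theorem is proved in \S~\ref{sec:main}. Applications and the counterexample are in \S~\ref{sec:app}.

\section*{Convention}
We write $\oo_F$ and $k_F$ for the valuation ring and the residue field of a valued field $F$, and $K^{\ur}$ for the completed maximal unramified extension of $K$. Elements $y_i\in C^\times$ are \emph{orthogonal} over $F$ if $v(\sum b_iy_i)=\min v(b_iy_i)$ for all finite sums with $b_i\in F$. The symbol $R\langle w\rangle$ denotes a $p$-adically completed PD-polynomial algebra, and $U_d$ the group of unipotent upper triangular matrices.

Galois cocycles are continuous. A cosimplicial abelian group is regarded as a complex with differential $\delta$. A complex is in $D^{\ge i}$ if its cohomology vanishes in degrees less than $i$. The numbering of \cite{Ohk} is that of the arXiv version.

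\section{Preliminaries}\label{sec:pre}

\subsection{Defectless fields}
The field $K$ is defectless if and only if every finite extension $F$ has an orthogonal basis over $K$ (\cite[\S~3.6]{BGR}). Such a basis can be chosen to contain $1$, so every element of $F$ has a closest point in $K$.

Finite extensions of a defectless field are defectless, and so is $K^{\ur}$. Indeed, by Krasner's lemma a finite extension of $K^{\ur}$ is the base change of an extension $F'/F$ of the same degree, with $F/K$ finite unramified. The residue extension of $F'/F$ is purely inseparable, so the base change preserves $e$ and $f$.

\subsection{$p$-bases}
Call a family $(T_j)_{j\in J}$ in $K^\times$ \emph{independent} if
\[
v\Bigl(\sum_\alpha b_\alpha^pT^\alpha\Bigr)=\min_\alpha v(b_\alpha^pT^\alpha)
\]
for all finite sums with $b_\alpha\in K$ and $\alpha\in\{0,\dots,p-1\}^{\oplus J}$. Equivalently, the monomials $T^{\alpha/p}$ are orthogonal over $K$. Call it a \emph{$p$-basis} of $K$ if, in addition, every $a\in K^\times$ is congruent to such a sum modulo $pa\oo_K$.

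\begin{lem}\label{lem:tower}
Let $(T_j)$ be a $p$-basis of $K$ and $K_\infty$ the completion of $K(T_j^{1/p^\infty}\mid j\in J)$. Then $K_\infty$ is perfectoid, and the $T^\alpha$ with $\alpha\in(\Z[1/p]\cap[0,1))^{\oplus J}$ form an orthogonal topological basis of $K_\infty$ over $K$.
\end{lem}
\begin{proof}
Put $F=K(T_j^{1/p}\mid j\in J)$. By orthogonality, the $p$-th power of an element of $F^\times$ lies in $K^\times(1+p\oo_F)$. Hence $(T_j^{1/p})$ is independent in $F$, and the second assertion follows by induction. For $a\in K^\times$ there is $b\in F$ with $a\equiv b^p$ modulo $pa$. Thus every $aT^\alpha$ is a $p$-th power modulo $paT^\alpha$. It follows that $v(K_\infty^\times)$ is $p$-divisible and that Frobenius is surjective on $\oo_{K_\infty}/p$.
\end{proof}

\begin{lem}\label{lem:basis}
Assume that $K$ is defectless. Every countable subset of $K$ lies in a closed subfield $K'$ which has a $p$-basis and for which $G_K\to G_{K'}$ is surjective.
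\end{lem}
\begin{proof}
Let $T_1,\dots,T_m$ be independent in $K$ and let $a\in K^\times$. The field $F=K(T_1^{1/p},\dots,T_m^{1/p})$ is defectless, so it contains a point $b=\sum b_\alpha T^{\alpha/p}$ closest to $a^{1/p}$. All terms of this sum have valuation at least $v(a)/p$. Hence
\[
T:=a-\sum b_\alpha^pT^\alpha\equiv y^p\pmod{pa},\qquad y:=a^{1/p}-b.
\]
Suppose that $T\notin pa\oo_K$. Then $v(T^{1/p}/y-1)>0$. By the choice of $b$, either $v(y)\notin v(F^\times)$, or some $F$-multiple of $y$ is a unit whose residue is not in $k_F$. In both cases $1,T^{1/p},\dots,T^{(p-1)/p}$ are orthogonal over $F$, so $T_1,\dots,T_m,T$ is independent. Thus, after adding at most one member to the family, $a$ satisfies the required congruence.

Start with the field generated by the given subset. Repeatedly apply this construction to one of its elements, adjoin the $b_\alpha$, and pass to the algebraic closure in $K$. Arrange the countably many steps so that every element which appears is eventually treated. We obtain a countable field $K_1$, algebraically closed in $K$, and a $p$-basis of its closure $K'$. Since $K_1$ is henselian, $G_{K'}=G_{K_1}$, which is a quotient of $G_K$.
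\end{proof}

\subsection{Dieudonn\'e-Manin bases}\label{subsec:DM}
The next theorem is \cite[Proposition~0.3]{Col} in the classical case. For general $C$ it is obtained by applying \cite[Th\'eor\`emes~8.2.10 and 11.1.9]{FF} to the modification of $V\otimes\oo$ by $\Xi$ on the Fargues-Fontaine curve.

\begin{thm}\label{thm:DM}
The $\B^+$-module $M(V)$ has a basis $e=(e_1,\dots,e_d)$ such that $\varphi^h(e_i)=p^{a_i}e_i$ for some $h\ge1$ and integers $a_1\le\dots\le a_d$. It is a basis of $\B^+[1/t]\otimes V$, and $\varphi^n(e)$ is a basis of $\Xi$ for every $n\in\Z$.
\end{thm}

Put $\U_{h,a}:=(\B^+)^{\varphi^h=p^a}$. This is $0$ for $a<0$ and $\Q_{p^h}$ for $a=0$. Assume that $K=K^{\ur}$, and write $g(e)=eX_g$. Then $X$ is a continuous cocycle whose $(i,j)$-entry lies in $\U_{h,a_j-a_i}$. So $X$ is block upper triangular, and its diagonal blocks form a $\Q_{p^h}$-linear representation $\rho$ of $G_K$. The map $\B^+\to W(k_C)[1/p]$ kills $\U_{h,a}$ for $a>0$, so $\rho$ is the matrix of the action on $D(V)$.

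\begin{lem}\label{lem:rho}
Let $V$ be de Rham and $K=K^{\ur}$.
\begin{enumerate}
\item[(i)] As a $\Q_p$-representation, $\rho$ is $C$-admissible.
\item[(ii)] If $\rho$ is trivial, then $\theta\varphi^n(X)$ is a coboundary in $U_d(C)$ for all $n\in\Z$.
\item[(iii)] If $V$ is semi-stable, then $\rho$ is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
The matrix $\theta\varphi^n(X)$ describes the action on $\Xi/t\Xi\cong C\otimes_KK^d$. A stable subspace of $C\otimes_KK^d$ is defined over $K$, as its reduced echelon basis shows. Therefore the diagonal blocks of $\theta\varphi^n(X)$ are trivial $C$-representations. Their sum over $0\le n<h$ is $C\otimes_{\Q_p}\rho$, which gives (i). For (ii), choose an invariant basis adapted to the stable flag. Its diagonal entries lie in $K^\times$ and may be scaled to $1$. For (iii), use the equivariant map $\Bst\to W(k_C)[1/p]$ given by $w_a\mapsto0$.
\end{proof}

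\section{Sen's theorem for defectless fields}\label{sec:Sen}
For a finite extension $F'/F$ of complete fields, put
\[
\dd(F'/F):=\inf_{y\in F'^\times}\bigl(v(\Tr_{F'/F}y)-v(y)\bigr)\ge0.
\]

\begin{thm}\label{thm:Sen}
Let $\rho:G_K\to GL_r(\Z_p)$ be $C$-admissible, and let $K_n$ be the field cut out by $\rho$ modulo $p^n$. Then $\dd(K_{n+1}/K_n)=0$ for large $n$. If $K$ is defectless, then $\rho(I_K)$ is finite.
\end{thm}

For an isometric automorphism $\sigma$ of $F$, put $s(\sigma,F):=\inf_{y\in F^\times}(v(\sigma y-y)-v(y))$.

\begin{lem}\label{lem:diff}
\begin{enumerate}
\item[(i)] $\dd$ is additive in towers and subadditive for composita of Galois extensions.
\item[(ii)] If $F'/F$ is cyclic of degree $p$ with generator $\sigma$, then $\dd(F'/F)=\min((p-1)s(\sigma,F'),1)$.
\item[(iii)] If $F_2/F$ is cyclic of degree $p^2$ with intermediate field $F_1$, then $\dd(F_2/F_1)\ge\min(\frac32\dd(F_1/F),\frac12)$.
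\end{enumerate}
\end{lem}
\begin{proof}
(i) For $F''/F'/F$, superadditivity is clear. For the reverse inequality, use $yz/\Tr_{F''/F'}(y)$ with $y\in F''$ and $z\in F'$ nearly optimal. The second assertion follows from $\dd(F'E/E)\le\dd(F'/F'\cap E)$.

(ii) The inequality $\ge$ follows from $\Tr\equiv(\sigma-1)^{p-1}$ modulo $p$. The inequality $\le$ follows from $\Tr(1)=p$ and from Euler's formula $\Tr(y^{p-1}/f'(y))=1$, where $y\notin F$ has minimal polynomial $f$.

(iii) Let $\sigma$ be a generator and $\tau=\sigma^p$. Put $\dd_1=\dd(F_1/F)$, $\dd_2=\dd(F_2/F_1)$, $a=s(\sigma,F_2)$ and $s_2=s(\tau,F_2)$. We may assume $\dd_1>0$ and $\dd_2<1/2$, so that $\dd_2=(p-1)s_2$. For small $\epsilon>0$, choose $y\in F_2$ with $\Tr_{F_2/F_1}y=1$ and $v(y)>-\dd_2-\epsilon>-1/2$. Put
\[
u=-\sum_{i=0}^{p-1}i\tau^iy,\qquad w=\sigma u-u,\qquad w'=\Tr_{F_2/F_1}(yw).
\]
Since $\sum i\tau^i\equiv-\tau(\tau-1)^{p-2}$ modulo $p$, we have $v(u)>-s_2-\epsilon$, hence $v(w)>a-s_2-\epsilon$. We have $\tau u-u=1-py$, so $v(\tau w-w)\ge1+v(y)$ and $v(w'-w)\ge1+2v(y)>0$. Therefore $\Tr_{F_1/F}w'$ is congruent to $\sum_{i<p}\sigma^iw=1-py$ modulo the maximal ideal, and is a unit. This gives $v(w')\le-\dd_1$, hence $v(w)\le-\dd_1$. Letting $\epsilon\to0$, we get $s_2\ge\dd_1+a$.

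Next choose $b\in F_2^\times$ with $\sigma b/b=1+z$ and $v(z)<s_2$ close to $a$. For the norm and trace of $F_2/F_1$ we have $\mathrm{Nm}(1+z)=1+\mathrm{Nm}(z)+\Tr(z')$ with $v(z')\ge v(z)$. Here $v(\Tr z')\ge v(z)+(p-1)s_2>pv(z)$. Testing $\sigma$ on $\mathrm{Nm}(b)$ gives $s(\sigma,F_1)\le pa$, so $\dd_1\le p(p-1)a$ by (ii). Thus $\dd_2\ge(p-1)(\dd_1+a)\ge(p-1+1/p)\dd_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sen}]
We use Ax's estimate \cite{Ax}: if $F/K$ is finite, $y\in C$ and $v(gy-y)\ge c$ for all $g\in G_F$, then $v(y-y')\ge c-2$ for some $y'\in F$.

Let $\mathfrak g$ be the intersection of the Lie algebra of $\rho(G_K)$ with $M_r(\Z_p)$. We may assume that its rank $m$ is positive. Fix $k\ge5$, and let $n$ be large in terms of $k$. Then $\rho(G_{K_n})=\exp(p^n\mathfrak g)$, and $g\mapsto p^{-n}(\rho(g)-1)$ identifies $\mathrm{Gal}(K_{n+k}/K_n)$ with $\mathfrak g/p^k$. Choose $m$ linear forms $M_r(\Z_p)\to\Z_p$ which restrict to a basis of the dual of $\mathfrak g$. Each such form $\ell$ defines a character $\chi:G_{K_n}\to\Z/p^k$ and a cyclic extension $F/K_n$ of degree $p^k$. The first layers of these $m$ extensions generate $K_{n+1}$.

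We claim that $\dd(F/K_n)\le2$. Choose $b\in GL_r(C)$ with $g(b)=b\rho(g)$. Ax's estimate gives $b_n\in GL_r(K_n)$ with $b_n^{-1}b=1+p^nu$, where $v(u)$ is bounded below independently of $n$. For $g\in G_{K_n}$ and large $n$, it follows that $gu-u\equiv p^{-n}(\rho(g)-1)$ modulo $p^k$. So $g\ell(u)-\ell(u)\equiv\chi(g)$ modulo $p^k$. By Ax's estimate again, some $y\in F$ satisfies $v(y-\ell(u))\ge k-2$. If $\chi(\sigma)=1$, then $\sigma y-y-1$ has valuation at least $k-2$ and trace $-p^k$. This proves the claim.

Let $\dd_1,\dots,\dd_k$ be the values of $\dd$ on the layers of $F/K_n$. By Lemma~\ref{lem:diff}, we have $\sum\dd_i\le2$ and $\dd_i\ge\min((3/2)^{i-1}\dd_1,1/2)$. Hence $\dd_1\le2/k$. Put $d_n=\dd(K_{n+1}/K_n)$. For one of the $m$ extensions we have $d_n\le m\dd_1$. Since $k$ is arbitrary, $d_n\to0$.

Now fix $k\ge5$ with $(3/2)^{k-1}>km$. Choose $n_0$ such that the above applies and $kd_n<1/2$ for all $n\ge n_0$. Take $n\ge n_0$ with $d_n$ maximal. Then $\dd_k\le\dd(K_{n+k}/K_n)\le kd_n<1/2$, so
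\[
(3/2)^{k-1}d_n/m\le\dd_k\le kd_n.
\]
Hence $d_n=0$, which proves the first assertion.

If $K$ is defectless, the infimum defining $d_n$ is attained on an orthogonal basis. So for large $n$ some element of $\oo_{K_{n+1}}$ has trace $1$. This forces the inertia subgroup of the $p$-group $\mathrm{Gal}(K_{n+1}/K_n)$ to be trivial.
\end{proof}

\section{Construction of cosimplicial rings of periods}\label{sec:const}
In this section and the next, $K$ has a $p$-basis $(T_j)_{j\in J}$ and $K_\infty$ is as in Lemma~\ref{lem:tower}. Put $A=W(\oo_{K_\infty}^\flat)$. Choose a generator $\xi$ of the kernel of $\theta:A\to\oo_{K_\infty}$. Let $\varpi$ be its reduction modulo $p$, and write $x^a=[\varpi^a]$ for $a\in\Z[1/p]$. Then $\xi\in x+pA^\times$.

\subsection{The nerve of the Kummer tower}
Let $R^n$ be the unit ball of the $(n+1)$-fold completed tensor power of $K_\infty$ over $K$, with structure maps $p_0,\dots,p_n$. Put $\Lambda=(\Z[1/p]/\Z)^{\oplus J}$. By Lemma~\ref{lem:tower}, the elements $p_k(T^\alpha)/p_0(T^\alpha)$ identify $R^n$ with the $p$-completed group ring $\oo_{K_\infty}[\Lambda^n]$. In particular, $R^n$ is $p$-torsion free and quasiregular semiperfectoid.

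For $y\in K_\infty^\times$, the ratio $p_k(y)/p_0(y)$ is a unit of $R^n$. So the elements $p_k(x^a)$ of $W(R^{n\flat})$ differ by units. This lets us multiply the cosimplicial modules below by $x^a$ without choosing a vertex.

Let $\Delta^n$ be the prismatic cohomology of $R^n$, and put $\cA^n=\A_{\cris}(R^n)$. These are cosimplicial rings with $\Delta^0=A$, and $\xi\Delta^\bullet$ is a cosimplicial ideal. We often omit the cosimplicial index. Put $\cN^i=\varphi^{-1}(\xi^i\Delta)$ for $i\ge0$, and $\cN^{-1}=\Delta$. We use the following known facts.
\begin{enumerate}
\item[(P1)] $\Delta^n/\xi$ is the $p$-completed union of the conjugate filtration $R^n=\Fil_0\subset\Fil_1\subset\cdots$, whose graded pieces are $p$-completed free $R^n$-modules. Hence $\Delta^n$ is the $(p,x)$-completion of a free $A$-module (\cite[Construction~7.6, Proposition~7.10]{BS}).
\item[(P2)] $\varphi/\xi^i$ induces an isomorphism $\cN^i/\cN^{i+1}\cong\Fil_i$ (\cite[Theorem~12.2]{BS}).
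\item[(P3)] There is a map $\Delta^n\to\cA^n$, functorial in $R^n$, which induces $\Delta^n\widehat\otimes_{A,\varphi}\cA^0\cong\cA^n$. On $\Delta^n/\varphi^{-1}(\xi)\cong\cA^n\widehat\otimes_{\cA^0}\oo_{K_\infty}$, the $i$-th step of the PD-filtration is $\cN^i/\varphi^{-1}(\xi)\cN^{i-1}$ (\cite[Theorem~5.2]{BS}, \cite[\S~5.2]{BL}).
\item[(P4)] The completed colimit of $\Delta^n$ along $\varphi$ is $\A_{\inf}(R^n_{\mathrm{perfd}})$, where $R^n_{\mathrm{perfd}}$ is the universal perfectoid $R^n$-algebra (\cite[Corollary~7.3]{BS}).
\end{enumerate}
These filtrations have $p$-torsion free quotients, so they may be reduced modulo $p$. We denote this reduction by a bar.

Let $\widetilde R^n$ be the ring of power-bounded elements of $R^n_{\mathrm{perfd}}[1/p]$, and put $P^n=W(\widetilde R^{n\flat})$. The map $R^n_{\mathrm{perfd}}\to\widetilde R^n$ and its tilt are almost isomorphisms. By the universal property, $\widetilde R^\bullet[1/p]$ represents the \v{C}ech nerve of $\mathrm{Spa}\,K_\infty\to\mathrm{Spd}\,K$. We have a map $\Delta^\bullet\to P^\bullet$, which is the identity in degree $0$.

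\subsection{Annuli}
Let $I=[r,s]$ with $r\in p^{\Z}$ and $s\in p^{\Z}\cup\{\infty\}$; all our intervals are of this form. Put $c_k=k/r$ for $k\ge0$ and $c_k=k/s$ for $k<0$. If $s=\infty$, we only allow $k\ge0$. For a module $E$ on which $(p,x)$ is a regular sequence, put
\[
E_I^\circ:=\Bigl(\sum_kp^{-k}x^{c_k}E\Bigr)^{\wedge}_p,\qquad E_I:=E_I^\circ[1/p].
\]
This is the $p$-completed base change from $Z=\Z_p[x^{1/p^\infty}]$ to $Z[x^{1/r}/p,\,p/x^{1/s}]$, where the last generator is omitted if $s=\infty$. The monomial basis of the latter ring shows that its reduction modulo $p$ is $\bigoplus_kx^{c_k}\overline Z/x^{c_{k+1}}\overline Z$. Since $(p,x)$ is regular on $E$, the base change agrees with the derived one, $E_I^\circ$ is $p$-torsion free, and
\begin{equation}\label{eq:modp}
E_I^\circ/p=\bigoplus_kx^{c_k}\overline E/x^{c_{k+1}}\overline E.
\end{equation}
For cosimplicial $\Delta^\bullet$-modules this decomposition is cosimplicial. Frobenius maps $\Delta_{pI}$ to $\Delta_I$, and maps $P_{pI}$ bijectively to $P_I$.

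For compact $I$, the rings $A_I$ and $P_I^n$ are the usual rings of functions on annuli. They form a sheaf for the pro-\'etale topology (\cite[Proposition~II.2.1]{FS}). So $P_I^1$ is the ring of continuous maps $f:G_K\to(\A_{\inf})_I$ with $f(\gamma g\gamma')=\gamma f(g)$ for $\gamma,\gamma'\in G_{K_\infty}$, and $P_I^2$ has a similar description.

The ring $A_I$ carries the Gauss valuations $v_u(\sum p^i[y_i])=\inf_i(i+u\,v(y_i^\sharp))$ for $u\in I$. By (P1), $\Delta^n_I$ is a completed direct sum of copies of $A_I$. We extend $v_u$ to it by taking the minimum over the coordinates. Then $v_u(y)$ is concave in $u$, and $\Delta_I^{n,\circ}$ is defined by $v_r\ge0$ and $v_s\ge0$.

\begin{lem}\label{lem:fibre}
If $I$ is compact and $1\in I$, the natural maps
\[
(\xi^i\Delta/\xi^{i+1}\Delta)[1/p]\to\xi^i\Delta_I/\xi^{i+1}\Delta_I,\qquad
(\cN^i/\cN^{i+1})[1/p]\to\Cone(\cN^{i+1}_{pI}\to\cN^i_{pI})
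\]
are termwise quasi-isomorphisms.
\end{lem}
\begin{proof}
Before inverting $p$, the sources are flat over $A/\xi$ and $A/\varphi^{-1}(\xi)$ respectively. The assertion follows by base change, since the kernel and cokernel of $A/\xi\to A_I^\circ/\xi$ are killed by a power of $p$.
\end{proof}

\begin{lem}[Maximum principle]\label{lem:max}
The maps $\Delta^n_{[1,\infty]}\to\Delta^n_{[1,s]}$ are injective. If $y\in\varprojlim_{s<\infty}\Delta^n_{[1,s]}$ satisfies $v_{p^m}(y)\ge-c(m+1)$ for some $c$ and all $m\ge0$, then $y\in\Delta^n_{[1,\infty]}$.
\end{lem}
\begin{proof}
Injectivity follows from (\ref{eq:modp}). A concave function on $[1,\infty)$ with such a lower bound is non-decreasing. After scaling, we may therefore assume that $y\in\Delta^\circ_{[1,s]}$ for all $s$. By successive approximation, it suffices to show that $\Delta^\circ_{[1,\infty]}/p=\varprojlim_s\Delta^\circ_{[1,s]}/p$.

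The left side consists of the summands of (\ref{eq:modp}) with $k\ge0$. Restriction from $[1,ps]$ to $[1,s]$ kills the summands with $k\le-2$. For $k=-1$ it is the inclusion $x^{-1/ps}\bD/\bD\subset x^{-1/s}\bD/\bD$. The intersection of these modules is zero, because $\bD/x$ is free over $\oo_{K_\infty}^\flat/\varpi$.
\end{proof}

\section{Cohomology of the rings of periods}\label{sec:prop}

\subsection{The Poincar\'e lemma}
Let $\cH=\mathrm{Spec}\,\F_p\langle w_j\mid j\in J\rangle$, with the group law for which $z_j=1+w_j$ is multiplicative. Adjoining all $p$-power roots of the $z_j$ gives a faithfully flat homomorphism $\cG\to\cH$. Its kernel is the diagonalizable group $\cT=\mathrm{Spec}\,\F_p[\Lambda]$.

For a representation $W$ of $\cG$, let $C^\bullet(W)=W\otimes\oo(\cG^\bullet)$ be its cochain complex. Let $W\langle w\rangle=W\otimes\oo(\cH)$, where $\cG$ acts on $\cH$ by translation. We filter $C^\bullet(W)$ and $C^\bullet(W\langle w\rangle)$ by the divided powers of all the variables $w_j$ which occur.

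\begin{lem}\label{lem:poincare}
We have $H^q(C^\bullet(W\langle w\rangle))=0$ for $q>0$, and $\Fil^iC^\bullet(W)\in D^{\ge i}$.
\end{lem}
\begin{proof}
The Rees algebras $\bigoplus_{i\in\Z}\Fil^i\lambda^{-i}$ of $\oo(\cG)$ and $\oo(\cH)$ define flat graded group schemes $\cG'$ and $\cH'$ over $\F_p[\lambda]$. The map $\cG'\to\cH'$ is again faithfully flat with kernel $\cT$, so $[\cH'/\cG']$ is the classifying stack of $\cT$. By flat descent, the complex $\bigoplus_i\Fil^iC^\bullet(W\langle w\rangle)\lambda^{-i}$ has cohomology $W^{\cT}[\lambda]$, placed in degree $0$. This gives the first assertion. It also shows that $\Fil^iC^\bullet(W\langle w\rangle)$ is acyclic for $i>0$.

Let $\Omega^q$ be the $q$-th exterior power of the span of the invariant forms $dz_j/z_j$. By the filtered PD-Poincar\'e lemma, $\Fil^iC^\bullet(W)$ has a resolution whose $q$-th term is $\Fil^{i-q}C^\bullet(W\langle w\rangle)\otimes\Omega^q$. The terms with $q<i$ are acyclic, which gives the second assertion.
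\end{proof}

Put $\cF^i=\bN^i/x^{1/p}\bN^{i-1}$, and write $x^a\cF^i$ for $x^a\bN^i/x^{a+1/p}\bN^{i-1}$. Make $\cA^\bullet\langle w\rangle=\cA^\bullet\langle w_j\mid j\in J\rangle$ cosimplicial by
\[
p_k(1+w_j)=[p_k(T_j^\flat)/p_0(T_j^\flat)](1+w_j).
\]

\begin{cor}\label{cor:hodge}
We have $H^1(\cA^\bullet\langle w\rangle)=0$, and $x^a\cF^i\in D^{\ge i}$ for all $a\in\Z[1/p]$.
\end{cor}
\begin{proof}
We have $\A_{\cris}(\F_p[\Lambda^n])/p=\oo(\cG^n)$. The cosimplicial map $\F_p[\Lambda^\bullet]\to R^\bullet/p$ and the K\"unneth formula for PD-envelopes give $\cA^n/p=\cA^0/p\otimes\oo(\cG^n)$, for any choice of vertex. This says that $\cA^\bullet/p=C^\bullet(\cA^0/p)$ for an action of $\cG$ on $\cA^0/p$. Likewise $\cA^\bullet\langle w\rangle/p=C^\bullet((\cA^0/p)\langle w\rangle)$. The first assertion follows by $p$-adic completeness.

By (P3), $\bD/x^{1/p}$ is the quotient of $\cA^\bullet/p$ by the divided powers of $\varpi$. So it equals $C^\bullet(\oo_{K_\infty}/p)$, and $\cF^i$ is its $\Fil^i$. In the same way, its invertible twist by $x^a$ is $C^\bullet(W)$, where $W$ is the term of degree $0$, and $x^a\cF^i=\Fil^iC^\bullet(W)$.
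\end{proof}

\subsection{Descent along Frobenius}
For $i\ge0$ and $a\in\Z[1/p]$, put
\[
Q^i(a):=\Cone\bigl(\varphi:x^{a/p}\bN^i\to x^{a+i}\bD\bigr).
\]
We have inclusions $Q^i(a+1)\subset Q^{i+1}(a)\subset Q^i(a)$.

\begin{lem}\label{lem:Q}
We have $Q^i(a)/Q^{i+1}(a)\in D^{\ge i+1}$, and $Q^i(a)/Q^i(b)\in D^{\ge i}$ for $a<b$.
\end{lem}
\begin{proof}
By (P1) and (P2), the images $E_j$ of $x^{(a+i-j)/p}\bN^j$ under $\varphi$ form an exhaustive increasing filtration of $E=x^{a+i}\bD/x^{a+i+1}\bD$. Moreover,
\[
E_j/E_{j-1}\cong x^{(a+i-j)/p}(\cF^j/\cF^{j+1}),
\]
which lies in $D^{\ge j}$ by Corollary~\ref{cor:hodge}. Since $Q^i(a)/Q^{i+1}(a)$ is quasi-isomorphic to $E/E_i$, the first assertion follows.

Next, $Q^{i+1}(a)/Q^i(a+1)=x^{a/p}\cF^{i+1}[1]$ lies in $D^{\ge i}$. Hence $Q^i(a)/Q^i(a+1)\in D^{\ge i}$, and so $Q^i(a)\in D^{\ge i}$ by $x$-adic completeness. Applying this to $i+1$ and using the first assertion, we get $Q^i(a)\in D^{\ge i+1}$. The second assertion follows.
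\end{proof}

We record how such vanishing will be used. Let $f:B'^\bullet\to B^\bullet$ be a map of cosimplicial rings, possibly without unit, which is bijective in degree $0$. The equality $H^0(\Cone f)=0$ means that $f$ is injective on $1$-cocycles. A $1$-cocycle of $\Cone f$ is a pair $(z,y)\in B'^2\times B^1$ with $\delta z=0$ and $f(z)=\delta y$. It is a coboundary exactly when it equals $(\delta y',f(y'))$ for some $y'\in B'^1$.

A matrix $X=1+(y_{ij})\in U_d(B^1)$ is a cocycle if and only if
\begin{equation}\label{eq:MC}
\delta y_{ij}=-\sum_{i<k<j}y_{ik}\cup y_{kj}\qquad(i<j).
\end{equation}
If (\ref{eq:MC}) holds for all smaller values of $j-i$, then its right side is a $2$-cocycle. Induction on $j-i$ gives the following.

\begin{lem}\label{lem:lift}
If $H^0(\Cone f)=0$, then a cocycle $X\in U_d(B^1)$ has at most one lift to a cocycle in $U_d(B'^1)$. A lift exists if every $1$-cocycle of $\Cone f$ of the form $(z,y_{ij})$ is a coboundary.
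\end{lem}

\begin{prop}\label{prop:frob}
Let $I$ be compact, and put $Q_I=\Cone(\varphi:\Delta_{pI}^\bullet\to\Delta_I^\bullet)$.
\begin{enumerate}
\item[(i)] If $1\notin I$, then $Q_I\in D^{\ge2}$. The same holds for $\Cone(\eta\Delta_{pI}\to\varphi(\eta)\Delta_I)$, where $\eta=\varphi^k(\xi)$ and $k\ge0$.
\item[(ii)] If $1\in I$, then $H^0(Q_I)=0$, and every $1$-cocycle $(z,y)$ of $Q_I$ with $y\in\xi\Delta_I^1$ is a coboundary.
\item[(iii)] If $I=[s,s]$ with $s\ge p$ and $y\in\Delta^1_{pI}$, then
\[
v_{ps}(y)\ge\min\bigl(v_s(\varphi y),v_{ps}(\delta y)\bigr)-3.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $Q_I^i=\Cone((\cN^i)^\circ_{pI}\to(\xi^i\Delta)_I^\circ)$. By (\ref{eq:modp}), $Q_I^i/p$ is a direct sum of complexes $Q^i(a)/Q^i(b)$. So $Q_I^i\in D^{\ge i}$ by Lemma~\ref{lem:Q}. Twisting by $\eta$ only shifts $a$ and $b$, since $\eta\equiv x^{p^k}$ modulo $p$.

(i) In this case $\xi$ is a unit of $A_I$. Since $\varphi^{-1}(\xi)^2\Delta^n\subset\cN^2\subset\Delta^n$ in each degree, we get $Q_I=Q_I^2[1/p]$. The twisted case is identical.

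(ii) By Lemmas~\ref{lem:fibre} and \ref{lem:Q}, the cone of $Q_I^2\to Q_I^1$ lies in $D^{\ge2}$ after inverting $p$. Hence so does $Q_I^1[1/p]$. By Lemma~\ref{lem:fibre} and (P2), it follows that $H^q(Q_I)$ injects into $H^q((\Delta^\bullet/\xi)/R^\bullet)[1/p]$ for $q\le1$. The last complex vanishes in degree $0$, and $(z,y)$ maps to the class of $y$ modulo $\xi$. Both assertions follow.

(iii) Now $\xi/p$ is a unit of $A_I^\circ$, so $p^2Q_I^0\subset Q_I^2\subset Q_I^0$. Hence $p^2$ kills $H^1(Q_I^0)$. Scale $y$ by a power of $p$ so that the minimum lies in $[0,1)$. Then $p^2(\delta y,\varphi y)=(\delta y',\varphi y')$ for some integral $y'$, and $p^2y=y'$ because $H^0(Q_I)=0$.
\end{proof}

\subsection{Comparison with Galois cochains}

\begin{prop}\label{prop:comp}
For compact $I$, the complex $\cC_I=\Cone(\Delta_I^\bullet\to P_I^\bullet)$ has $H^0(\cC_I)=0$. If $I\subset(0,1]$, then $\cC_I$ and $\Cone(\xi\Delta_I^\bullet\to\xi P_I^\bullet)$ lie in $D^{\ge2}$.
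\end{prop}
\begin{proof}
Frobenius is bijective on $P$, so there is a triangle $Q_{I/p}\to\cC_I\to\cC_{I/p}$, and a similar one for the twisted complexes. By Proposition~\ref{prop:frob}, it suffices to show that $\Cone(\eta\Delta_I\to\eta P_I)\in D^{\ge2}$ when $I=[r,s]$, $s\le p^{-2}$ and $\eta\in\{1,\varphi^2(\xi)\}$.

First consider $\overline\cC(a,b)=\Cone(x^a\bD/x^b\bD\to x^a\overline P/x^b\overline P)$. By (P4), it receives a map from
\[
\varinjlim_n\Cone\bigl(\varphi^n:x^a\bD/x^b\bD\to x^{p^na}\bD/x^{p^nb}\bD\bigr)
\]
whose cone has almost zero cohomology. The $n$-th term is an iterated extension of the complexes $Q^0(p^ja)/Q^0(p^jb)$ for $1\le j\le n$. For any $a'<b'$, the map
\[
Q^0(a'+2)/Q^0(b'+2)\to Q^0(a')/Q^0(b')
\]
factors through $Q^2(a')/Q^2(b')$, so it is zero on $H^0$ and $H^1$. Since $\sum_{j\ge1}2p^{-j}<3$, the map $\overline\cC(a+3,b+3)\to\overline\cC(a,b)$ is zero on $H^0$ and $H^1$.

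Now put $\cC(a)=\Cone(x^a\eta\Delta_I^\circ\to x^a\eta P_I^\circ)$ and $e=1/s\ge4$. In $A_I^\circ$, the element $x^e$ divides $p$, and $p$ divides a power of $x$. So $\cC(a)$ is $x$-adically complete, and by (\ref{eq:modp}) the quotient $\cC(a)/\cC(a+e)$ is a direct sum of complexes $\overline\cC(a',a'+e)$. Therefore a cocycle of degree at most $1$ in $\cC(a+3)$ is the sum of a coboundary from $\cC(a)$ and a cocycle in $\cC(a+4)$. Iterating and summing the series, we see that it is a coboundary in $\cC(a)$. Inverting $x$ finishes the proof.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}
Fix $h\ge1$ and integers $a_1\le\dots\le a_d$. Let $\mathcal U\subset U_d(\B^+)$ be the group of matrices whose $(i,j)$-entry, for $i<j$, lies in $\U_{h,a_j-a_i}$ and is zero if $a_i=a_j$. The following is our $H^1_g=H^1_{\st}$-type theorem.

\begin{prop}\label{prop:key}
Assume that $K$ is defectless and $K=K^{\ur}$. Let $X:G_K\to\mathcal U$ be a cocycle such that $\theta\varphi^n(X)$ is a coboundary in $U_d(C)$ for all $n\in\Z$. Then $X_g=Y^{-1}g(Y)$ for some $Y\in U_d(\Bst)$.
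\end{prop}
\begin{proof}
Step~1: reductions. The group $\mathcal U$ is metrizable. So $X$ has separable image, and it is trivial on a countable intersection of open subgroups. Each element of $\B^+$ is a limit of finite sums $\sum p^i[y_i]$, and each element of $C$ is a limit of algebraic elements. Hence $X$ and the matrices trivializing the $\theta\varphi^n(X)$ involve only countably many elements of $K$. By Lemma~\ref{lem:basis}, they come from a closed subfield $K'$ with a $p$-basis, whose residue field we may take to contain $\overline{\F}_p$.

We replace $K$ by $K'$, and will find $Y$ using only the variables $w_{T_j}$. From now on we use the $p$-basis and no longer need $K$ to be defectless.

For $a>0$ we have $H^1(G_{K_\infty},\U_{h,a})=0$. Indeed, by descent this group injects into a sum of copies of $H^1(\oo(a/h))$ on the Fargues-Fontaine curve of $K_\infty^\flat$, which vanishes (\cite[Propositions~II.2.1 and II.2.5~(iii)]{FS}). By d\'evissage we may change $X$ within its class in $H^1(G_K,\mathcal U)$ so that it is trivial on $G_{K_\infty}$. Then $X_n:=\varphi^n(X)$ is a cocycle in $U_d(P_I^1)$ for all $n\in\Z$ and all compact $I$.

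A matrix trivializing $\theta(X_n)$ is now fixed by $G_{K_\infty}$, so it lifts to $\beta_n\in U_d(A[1/p])$. Thus
\[
X_n':=p_0(\beta_n)\,X_n\,p_1(\beta_n)^{-1}\equiv1\pmod\xi.
\]

Step~2: lifting over annuli. By a lift over $I$ we mean a lift to a cocycle in $U_d(\Delta_I^1)$. Lifts are unique by Lemma~\ref{lem:lift} and Proposition~\ref{prop:comp}, and $X_n$ has a lift if and only if $X_n'$ has one. We show by induction on $k\ge0$ that every $X_n$ has a lift over $[r,p^k]$ for every $r\le1$.

For $k=0$, apply Lemma~\ref{lem:lift} and Proposition~\ref{prop:comp} to $\xi\Delta_I\to\xi P_I$. This gives a lift of $X_n'$ which is congruent to $1$ modulo $\xi$.

Assume the assertion for $k$, and consider the lift of $X_{n+1}'$ over $I=[r/p,p^k]$. It restricts to the lift over $[r/p,1]$. By Lemma~\ref{lem:fibre}, it is therefore congruent to $1$ modulo $\xi$. By Proposition~\ref{prop:frob}~(ii) and Lemma~\ref{lem:lift}, it is the image under $\varphi$ of a cocycle over $pI=[r,p^{k+1}]$. This cocycle lifts $\varphi^{-1}(X_{n+1}')$. Undoing the change of basis $\varphi^{-1}(\beta_{n+1})$ gives a lift of $X_n$.

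We obtain compatible lifts $\widetilde X_n$ over all compact intervals.

Step~3: extension to $[1,\infty]$. Fix $i<j$ and let $y_n$ be the $(i,j)$-entry of $\widetilde X_n$. The cocycle $X_{n+h}$ is the conjugate of $X_n$ by $\mathrm{diag}(p^{a_1},\dots,p^{a_d})$. So uniqueness of lifts gives
\[
\varphi(y_n)=y_{n+1},\qquad y_{n+h}=p^{a_j-a_i}y_n.
\]
We prove by induction on $j-i$ that $y_n\in\Delta^1_{[1,\infty]}$ for all $n$. By (\ref{eq:MC}) and the induction hypothesis, $\delta y_n\in\Delta^2_{[1,\infty]}$. Hence there is a constant $c$ such that $v_s(\delta y_n)\ge-c$ for all $s\ge1$ and $0\le n<h$. Put $\mu_m=\min_{0\le n<h}v_{p^m}(y_n)$. Proposition~\ref{prop:frob}~(iii) gives
\[
\mu_{m+1}\ge\min(\mu_m,-c)-3\qquad(m\ge1).
\]
So Lemma~\ref{lem:max} applies to $y_n$. Thus every $\widetilde X_n$ is a cocycle in $U_d(\Delta^1_{[1,\infty]})$.

Step~4: trivialization. The map of (P3) sends $x$ to $[\varpi]^p\in p\cA^n$, so it extends to $\Delta^\bullet_{[1,\infty]}\to\cA^\bullet[1/p]$. Let $X^{\cris}$ be the image of $\widetilde X_{-1}$. By Corollary~\ref{cor:hodge} and d\'evissage,
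\[
X^{\cris}=p_0(Y)^{-1}p_1(Y)\qquad\text{for some }Y\in U_d(\cA^0\langle w\rangle[1/p]).
\]
For $g\in G_K$, the map $R^1\to\oo_C$ given by $a\otimes b\mapsto a\,g(b)$ induces a map $\cA^1\langle w\rangle[1/p]\to\Bst$ with $w_j\mapsto w_{T_j}$. It sends $p_0(Y)$ to $Y$ and $p_1(Y)$ to $g(Y)$. Since the map of (P3) is $\varphi$-semi-linear, it sends $X^{\cris}$ to $\varphi(X_{-1,g})=X_g$. Hence $X_g=Y^{-1}g(Y)$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The field $K^{\ur}$ is defectless. By Lemma~\ref{lem:rho}~(i) and Theorem~\ref{thm:Sen}, $I_K$ acts on $D(V)$ through a finite quotient. So there is a finite extension $L/K$ such that $I_L$ acts trivially on $D(V)$.

For any such $L$, the cocycle $X$ of \S\S~\ref{subsec:DM} takes values in $\mathcal U$ on $I_L$. By Lemma~\ref{lem:rho}~(ii), Proposition~\ref{prop:key} applies over $L^{\ur}$. Then $eY^{-1}$ is an $I_L$-invariant basis of $\Bst\otimes M(V)$, so $V|_L$ is semi-stable. The converse is Lemma~\ref{lem:rho}~(iii).
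\end{proof}

\section{Applications}\label{sec:app}

\subsection{The discretely valued case}
Let $K$ be discretely valued, with any residue field. We use the notation of \cite{Ohk}. In particular, $\oo_{K_0}\subset\oo_K$ is a Cohen ring, $(t_j)$ lifts a $p$-basis of $k_K$, and
\[
\A_{\cris,C/K_0}=\A_{\cris}\langle u_j\rangle,\qquad u_j=t_j-[t_j^\flat].
\]

\begin{prop}\label{prop:dvr}
Let $V$ be de Rham in the sense of \cite{Ohk}, and put $\Xi=(\B^+_{\dr,C/K}\otimes_K\mathbb D_{\dr}(V))^{\nabla=0}$. Then $(V,\Xi)$ is de Rham in our sense. For any choice of $K_0$, it is semi-stable if and only if $V$ is $\B_{\st,C/K_0}$-admissible.
\end{prop}

In particular, $\B_{\st,C/K_0}$-admissibility does not depend on $K_0$. This question was left aside in \cite[Remark~4.7~(iii)]{Ohk}.

\begin{proof}
The first assertion follows from \cite[Proposition~5.4]{Ohk}, which says that $\B^+_{\dr,C/K}\otimes\Xi$ has an invariant basis. For the second we may assume $K=K^{\ur}$ by \cite[Remark~4.8]{Ohk}.

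Suppose that $V$ is $\B_{\st,C/K_0}$-admissible. Its restriction to $G'=G_{K^{\pf}}$ is semi-stable in Fontaine's sense (\cite[\S~4.2]{Ohk}), and $\Xi$ is its usual de Rham lattice by the proof of \cite[Proposition~5.4]{Ohk}. So a basis of $\mathbb D_{\st}(V|_{G'})$ is a basis of $\B^+_{\st,C/K_0}\otimes M(V)$. It differs from a basis of $\mathbb D_{\st}(V)$ by an invertible matrix over $(\B_{\st,C/K_0})^{G'}$. Expansion in the $u_j$ shows that this ring lies in $\B^+_{\cris,C/K_0}$. Hence $\B^+_{\st,C/K_0}\otimes M(V)$ has a $G_K$-invariant basis. Sending the $u_j$ and the logarithm to $0$ gives an equivariant map to $W(k_C)[1/p]$. So $G_K$ acts trivially on $D(V)$, and $V$ is semi-stable by Main Theorem.

For the converse we follow the method of \cite{Bre}. Let $\pi$ be a uniformizer, with Eisenstein polynomial $E$ of degree $e_K$ over $K_0$. Put $\widehat A=\A_{\cris,C/K_0}\langle w\rangle$, where $G_K$ acts on $w$ as on $w_\pi$. The element $u=[\pi^\flat]/(1+w)$ is invariant. Define $\varphi$ by $\varphi(t_j)=t_j^p$ and $\varphi(1+w)=(1+w)^p$, and put $N=-(1+w)\partial_w$. Both commute with $G_K$, and $N(u)=u$ and $N\varphi=p\varphi N$.

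Let $S\subset\widehat A$ be the $p$-adic completion of $\oo_{K_0}[u,E(u)^n/n!]$. We claim that $\widehat A^{G_K}=S$. Embed $\widehat A$ in $\B^+_{\dr,C/K}[[w]]=\B^+_{\dr,C/K}[[u-\pi]]$, whose invariants are $K[[u-\pi]]$ (\cite[Proposition~3.16, Corollary~4.3]{Ohk}). Via $u\mapsto[\pi^\flat]$ and $t_j\mapsto[t_j^\flat]$, the ring $\A_{\inf}$ is topologically free over $\oo_{K_0}[[u]]$, with $1$ as a basis vector. The coefficient of $1$ extends to compatible retractions $\A_{\cris}\to S$ and $\B_{\dr}^+\to K[[u-\pi]]$. Given $f\in\widehat A^{G_K}$, set $w=u_j=0$ and apply the retraction. The result is an element of $S$ with the same image in $K[[u-\pi]]$ as $f$. This proves the claim.

Write each $a\in K^\times$ as $\pi^nf(\pi)$, with $f\in\oo_{K_0}[u]$ and $f(\pi)$ a unit. The rule
\[
1+w_a\mapsto[a^\flat/(\pi^\flat)^n](1+w)^n/f(u)
\]
defines an equivariant map $\Bst\to\widehat A[1/p]$. If $V$ is semi-stable, Lemma~\ref{lem:rho} and Proposition~\ref{prop:key} therefore give $X_g=Y^{-1}g(Y)$ with $Y\in U_d(\widehat A[1/p])$. The matrix $N(Y)Y^{-1}$ is invariant, so its entries lie in $S[1/p]$.

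Let $\oo$ be the ring of analytic functions over $K_0$ on the open disc $v(u^{e_K})>1/(p(p-1))$. Then $\varphi(S)\subset\oo\subset S[1/p]$ and $\oo=K_0\oplus N(\oo)$. We may replace $Y$ by $\Phi\varphi^h(Y)\Phi^{-1}$, where $\Phi=\mathrm{diag}(p^{a_i})$. Then $N(Y)Y^{-1}$ has entries in $\oo$. By induction on $j-i$ we find $Z\in U_d(\oo)$ such that $N(ZY)(ZY)^{-1}$ has entries in $K_0$. Hence $N^d(ZY)=0$, so the entries of $ZY$ lie in $\B^+_{\cris,C/K_0}[\log(1+w)]$.

This ring is equivariantly isomorphic to $\B^+_{\st,C/K_0}$. Indeed, write $p^\flat=(\pi^\flat)^{e_K}\eta^\flat$, and choose a power $q$ of $p$ and $\eta_0\in\oo_{K_0}$ with $\theta([\eta^\flat])^q\equiv\eta_0$ modulo $p$. The logarithm of $[p^\flat]$ then corresponds to $e_K\log(1+w)+q^{-1}\log([\eta^\flat]^q/\eta_0)$. Thus $e(ZY)^{-1}$ is an invariant basis of $\B_{\st,C/K_0}\otimes V$.
\end{proof}

\subsection{Cohomology of proper smooth rigid spaces}
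Let $\mathcal X$ be a proper smooth rigid space over $K$ and $V=H^i_{\text{\'et}}(\mathcal X_C,\Q_p)$. By \cite[Theorem~13.1]{BMS}, $\Xi=H^i_{\cris}(\mathcal X_C/\B_{\dr}^+)$ is a functorial lattice in $\B_{\dr}\otimes V$, and $\Xi/t\Xi=C\otimes_KH^i_{\dr}(\mathcal X)$. So $V$ is de Rham, and Main Theorem gives the following.

\begin{cor}
If $K$ is defectless, then $H^i_{\text{\rm\'et}}(\mathcal X_C,\Q_p)$ becomes semi-stable over a finite extension of $K$.
\end{cor}

\subsection{Fields with defect}

\begin{prop}\label{prop:defect}
Let $K$ be perfectoid. Every de Rham representation of $G_K$ becomes semi-stable over a finite extension if and only if $K$ is defectless.
\end{prop}
\begin{proof}
One implication is Main Theorem. Suppose that $K$ is not defectless. Tame extensions have no defect, so the wild inertia group is non-trivial. Hence there are a finite extension $F/K$ and a character $G_F\to\Z/p$ which is non-trivial on $I_F$. Since $G_F=G_{F^\flat}$, Artin-Schreier-Witt theory lifts it to $\chi:G_F\to\Z_p$, and $\chi(I_F)$ is infinite.

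Let $V$ be induced from the character $(1+p^2)^\chi$, and put $\Xi=\B_{\dr}^+\otimes V$. By almost purity, every $C$-representation of $G_K$ is trivial, so $V$ is de Rham. But $D(V)=W(k_C)[1/p]\otimes V$, on which no open subgroup of $I_K$ acts trivially. By Lemma~\ref{lem:rho}~(iii), $V$ is not semi-stable over any finite extension.
\end{proof}

For example, the theorem fails for the completion of $\Q_p(\mu_{p^\infty})$. On the other hand, every $K$ has a spherically complete immediate extension. Applying Main Theorem there, we see that over any $K$ a de Rham representation becomes semi-stable over a complete extension with finite ramification index and finite residue degree.

\end{document}
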